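\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\loc}[1]{\lceil #1\rceil}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Which $3$-manifolds are coarsely K\"ahler?]
{Which $3$-manifolds are quasi-isometric to K\"ahler manifolds?}
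\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dimca and Suciu proved that a K\"ahler group which is the fundamental
group of a closed $3$-manifold is finite. We show that the underlying
obstruction needs no group at all: if a K\"ahler manifold and a
$3$-manifold, both uniformly simply connected and of bounded geometry,
are quasi-isometric, then they are compact. More generally, no such
K\"ahler manifold is quasi-isometric to a coarse Poincar\'e duality
complex of dimension $3$. Uniform simple connectivity of the K\"ahler
manifold cannot be weakened to simple connectivity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Fundamental groups of compact K\"ahler manifolds are known as
\emph{K\"ahler groups}. Answering a question of Goldman and Donaldson,
Dimca and Suciu \cite{DS} showed that no infinite fundamental group of a
closed $3$-manifold is K\"ahler. Other proofs were found by Kotschick
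\cite{Ko1} and by Biswas, Mj and Seshadri \cite{BMS}. Kotschick
\cite{Ko2} later allowed manifolds with boundary, which adds only the
orientable surface groups. Quasi-projective $3$-manifold groups were
studied by Friedl--Suciu \cite{FS} and classified by Biswas--Mj
\cite{BM}.

The theorem has also been extended to some Poincar\'e duality groups of
dimension $3$ ($\PD(3)$ groups). Such a group is not K\"ahler if it has
positive first Betti number (Kotschick \cite{Ko1}), if it lacks property
$T$ (Delzant, see \cite[Theorem 4.3]{BMS}), or if it is residually finite
(Rudd \cite{Ru}, building on Bader--Sauer \cite{BS}).

All these arguments use the group in an essential way, through Betti
numbers, Albanese maps, finite covers or property $T$. None of these
tools is invariant under quasi-isometry, and none is available for a
K\"ahler manifold without symmetries.

\subsection{}
We ask whether the theorem of Dimca and Suciu is really a statement about
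the large-scale geometry of universal covers. Manifolds will be connected
and without boundary. A Riemannian manifold has \emph{bounded geometry}
if it is complete, its injectivity radius is positive, and its curvature
tensor is bounded along with each covariant derivative. It is
\emph{uniformly simply connected} if for each $r$ there is an $R$ such
that, for all $x$, loops in the ball $B(x,r)$ contract in $B(x,R)$. The
universal cover of any closed manifold has both properties.
Quasi-isometries are meant in the coarse sense, so they need not be
continuous or preserve dimension.

\begin{theorem}\label{thm:main}
Let $X$ be a K\"ahler manifold and $M$ a Riemannian $3$-manifold, both
uniformly simply connected and of bounded geometry. If $X$ is
quasi-isometric to $M$, then $X$ and $M$ are compact.
\end{theorem}

The theorem of \cite{DS} is the case where $X$ and $M$ cover closed
manifolds with the same fundamental group. Here there is no group action,
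no assumption on the sign of the curvature, and no restriction on
$\dim X$. The proof does not use geometrization. Indeed, what it needs
from $M$ is Poincar\'e duality, in the coarse form introduced by Kapovich
and Kleiner \cite{KK}; see Definition~\ref{def:pd}.

\begin{theorem}\label{thm:pd}
A uniformly simply connected K\"ahler manifold of bounded geometry is not
quasi-isometric to any coarse $\PD(3)$ complex.
\end{theorem}

\begin{cor}\label{cor:groups}
Let $G$ be an infinite fundamental group of a closed $3$-manifold, or a
finitely presented $\PD(3)$ group. Then no uniformly simply connected
K\"ahler manifold of bounded geometry is quasi-isometric to $G$. In
particular, no K\"ahler group is quasi-isometric to $G$.
\end{cor}

The word ``uniformly'' is needed: in Remark~\ref{rem:tate} we give a
simply connected K\"ahler surface of bounded geometry which is
quasi-isometric to $\mathbb{H}^2\times\R$.

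The closest precedent for working without a group is the theory of ends
of complete K\"ahler manifolds, due to Gromov \cite{Gr},
Arapura--Bressler--Ramachandran \cite{ABR} and Napier--Ramachandran
\cite{NR}. It shows that a noncompact simply connected K\"ahler manifold
of bounded geometry has one end. This gives Theorem~\ref{thm:main} when
$M$ has several ends, but does not apply to $M=\R^3$ or
$M=\mathbb{H}^3$.

\subsection{}
The proof turns on whether $X$ carries probability densities that are
almost pluriharmonic. These \emph{pluriharmonic sequences} are defined in
\S\ref{sect:weights}. In \S\ref{sect:duality}, we use coarse duality to
attach to $X$ an alternating $3$-form on $1$-forms, which plays the role
of the triple cup product in \cite{DS}. In \S\ref{sect:kahler} we prove
the key analytic result: a K\"ahler manifold with no pluriharmonic
sequence satisfies a coboundary inequality in $\ell^p$ for all $1<p\le2$.
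In \S\ref{sect:lp} we show that a non-amenable coarse $\PD(3)$ complex
cannot satisfy all these inequalities. In \S\ref{sect:hodge} we show that
a pluriharmonic sequence supports enough Hodge theory to contradict
duality. The theorems are deduced in \S\ref{sect:proof}.

We do not treat $3$-manifolds with boundary. It is natural to expect a
coarse form of \cite{Ko2}: in that case a noncompact $X$ should map
properly and holomorphically onto the plane or the disc.

\section{Bounded geometry and pluriharmonic sequences}
\label{sect:weights}

\subsection{}
From now on, $(X,\omega)$ is a noncompact K\"ahler manifold of bounded
geometry and complex dimension $n$. Multiplying by $\C\mathbb{P}^1$, we
may assume $n\ge2$. Put $\omega_j=\omega^{n-j}/(n-j)!$ and
$d^c=i(\bar\partial-\partial)$. Let $J$ act multiplicatively on forms,
with $d^cf=J\,df$. On functions, $\Delta=\Lambda dd^c$ is the
non-positive Laplacian. For real $1$-forms $a,b$ and any $2$-form $\tau$,
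we have $a\wedge Jb\wedge\omega_1=\langle a,b\rangle\vol$ and
$\tau\wedge\omega_1=\Lambda\tau\,\vol$, as well as the Hodge--Riemann
identity
\begin{equation}\label{eq:hr}
\tau\wedge J\bar\tau\wedge\omega_2=(|\Lambda\tau|^2-|\tau|^2)\vol .
\end{equation}
Stokes' formula with cut-off functions then gives
\begin{equation}\label{eq:ddc}
\|dd^cf\|_2=\|\Delta f\|_2\qquad\text{if } df,\ \Delta f\in L^2 .
\end{equation}

We write $\beta=O_\infty(A)$ if the form $\beta$ and each of its covariant
derivatives are pointwise at most a constant times $A$. A form is
\emph{bounded} if it is $O_\infty(1)$. A positive function $\rho$ is
\emph{tame} if $\rho=O_\infty(\rho)$, that is, if $d\log\rho$ is bounded.
A tame function takes comparable values at nearby points, so it tends to
zero at infinity if it lies in some $L^p$, $p<\infty$. For sequences, the
constants in these definitions must be uniform.

Set $\loc\beta(x)=\sup_{B(x,R)}|\beta|$, where $R$ is a large constant
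which may be increased finitely many times. If $|\beta|$ and its
Lipschitz constant are at most $L$ on $B(x,R+1)$, then
\begin{equation}\label{eq:interp}
\loc\beta(x)^{2n+1}\le C_L\int_{B(x,R+1)}|\beta| .
\end{equation}

\subsection{}
Let $\square$ be the Hodge Laplacian. Choose an even real Schwartz
function $\chi$ with $\chi(0)=1$ and Fourier transform supported in
$[-1,1]$. Put $S=\chi(\sqrt\square)$ and $Q=d^*\square^{-1}(1-S)$. Both
operators are bounded on $L^2$ and have propagation at most $1$; see
\cite{CGT}. They therefore act on all smooth forms, and by elliptic
regularity they preserve bounded forms. The operator $S$ commutes with
$d$ and $d^c$, and
\begin{equation}\label{eq:smooth}
1-S=dQ+Qd,\qquad
|S\beta|(x)+\|Q\beta\|_{L^2(B(x,1))}\le C\|\beta\|_{L^2(B(x,2))}.
\end{equation}

\subsection{}
Fix $\epsilon_0>0$ much smaller than the convexity radius, and a maximal
$\epsilon_0$-separated set $V\subset X$. Choose a partition of unity
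$\{\varphi_v\}_{v\in V}$ with uniformly bounded derivatives, such that
$\varphi_v$ is supported in $B(v,2\epsilon_0)$ and $\varphi_v(v)=1$. For
$r\ge6\epsilon_0$, the Rips complex $P=P_r$ has as simplices the subsets
of $V$ of diameter at most $r$. Let $t_v$ be its barycentric coordinates,
and define $\phi\colon X\to P$ by $t_v\circ\phi=\varphi_v$. We write $\W$
for the Whitney map from cochains to forms on $P$.

The \emph{envelope} of a cochain $c$ is the function on vertices
\[
c^\sharp(v)=\sup\nolimits_\sigma K^{-d(v,\sigma)}|c(\sigma)| .
\]
Here $d$ is the graph distance, and $K$ is at least twice the maximal
vertex degree. The envelope dominates $c$, changes by a factor at most
$K$ along an edge, and satisfies $\|c^\sharp\|_p\le C\|c\|_p$ for all
$p\ge1$. If $c\ne0$ is bounded, then $\sum_v c^\sharp(v)\varphi_v$ is
tame.

Call $X$ \emph{amenable} if there are finite sets $E_k\subset V$ with
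$|\partial E_k|/|E_k|\to0$ in the $1$-skeleton of $P$. This property is
invariant under quasi-isometry. If it fails, then $\|f\|_p\le
Cp\,\|\delta f\|_p$ for $f\in\ell^p(V)$, and the bottom $\lambda_0$ of the
spectrum of $-\Delta$ is positive \cite{Ka}. By interpolation, the heat
semigroup then decays exponentially on $L^p$ for $1<p<\infty$. Hence the
Green operator $\G=(-\Delta)^{-1}$ is bounded on $L^p$, locally uniformly
in $p$.

\subsection{}
The next notion is a version of Garnett's harmonic measures \cite{Ga},
with $dd^c$ in place of the Laplacian.

\begin{definition}
A \emph{pluriharmonic sequence} on $X$ is a uniformly tame sequence of
functions $\rho_k$ with $\int\rho_k=1$ and $\int|dd^c\rho_k|\to0$.
\end{definition}

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item If $X$ is amenable, it has a pluriharmonic sequence with
$\int\rho_k\loc{d\log\rho_k}\to0$.
\item If $X$ has no pluriharmonic sequence, there is a constant $C_0$
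such that
\begin{equation}\label{eq:np}
\int\rho\le C_0\int|dd^c\rho|\qquad\text{for all } 0\le\rho\in C_c^\infty(X).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\sum_v(1_{E_k})^\sharp(v)\varphi_v$ has integral at
least $c|E_k|$. It is locally constant away from a bounded neighborhood
of $V\setminus E_k$, and its integral over that neighborhood is
$O(|\partial E_k|)$. Normalize it.

(2) Otherwise there are $0\le f_k\in C_c^\infty$ with $\int f_k=1$ and
$\int|dd^cf_k|\to0$. Since the curvature is bounded, $e^{-t\square}$ has
norm at most $e^{(L-1)t}$ on integrable $2$-forms, for some $L>1$. Put
\[
\rho_k=Le^{L}\int_1^\infty e^{-Lt}e^{t\Delta}f_k\,dt .
\]
Then $\int\rho_k=1$ and $\int|dd^c\rho_k|\to0$. Interior estimates and
the parabolic Harnack inequality give
$e^{t\Delta}f_k=O_\infty(e^{(t+1)\Delta}f_k)$, uniformly for $t\ge1$.
Thus the $\rho_k$ are uniformly tame.
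\end{proof}

\section{Coarse duality and a triple product}
\label{sect:duality}

\subsection{}
Let $Y$ be a connected CW-complex, with distances measured in its
$1$-skeleton. We say that $Y$ has \emph{bounded geometry} if its
$2$-cells are attached along edge loops of bounded length and, in each
dimension, there are uniform bounds on the diameters of the cells, on
the number of cells near a vertex, and on the incidence numbers. It is
\emph{uniformly acyclic} if, for all $j$ and $r$, there is an $R$ such
that every reduced integral $j$-cycle in an $r$-ball bounds in the
concentric $R$-ball.

A map between groups of chains or cochains is \emph{controlled} if its
matrix entries are bounded, and vanish for pairs of cells that are far
enough apart. Such a map acts on infinite chains and cochains, and is
bounded on $\ell^p$ uniformly in $p\in[1,\infty]$.

\begin{definition}\label{def:pd}
A \emph{coarse $\PD(3)$ complex} is a simply connected, uniformly acyclic
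complex $Y$ of bounded geometry, with a chain homotopy equivalence
$\D\colon C_c^{3-*}(Y;\Z)\to C_*(Y;\Z)$ such that $\D$, a homotopy
inverse $\D'$, and the two homotopies are controlled.
\end{definition}

Such a complex is unbounded, since $H^3_c(Y)\neq 0$ and $Y$ is acyclic.
A uniformly acyclic, simply connected $3$-manifold with a triangulation
of bounded geometry is an example, by the dual cell proof of Poincar\'e
duality.

A finitely presented orientable $\PD(3)$ group $G$ gives another example.
Let $Y$ be the universal cover of a $K(G,1)$ with finite skeleta. Then
$C_c^{3-*}(Y)$ and $C_*(Y)$ are both equivariantly homotopy equivalent to
a projective resolution of $\Z$, and equivariant maps between finitely
generated free $\Z G$-modules are controlled.

Suppose a uniformly acyclic $Y$ of bounded geometry is quasi-isometric to
$X$. The method of acyclic carriers gives controlled chain maps
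\begin{equation}\label{eq:F}
F\colon C_*(P_r)\to C_*(Y),\qquad F'\colon C_*(Y)\to C_*(P_r)
\end{equation}
in degrees at most $5$, once $r$ is large. In degrees at most $4$ there
are controlled homotopies from $FF'$ to the identity, and from the
restriction of $F'F$ to $P_{6\epsilon_0}$ to the inclusion. We fix such
an $r$.

\subsection{}
In the rest of this section, $X$ is uniformly simply connected. Choose
minimizing geodesics $\gamma_{vw}$ between points of $V$, with
$\gamma_{wv}$ the reverse of $\gamma_{vw}$. For a function $f$ and a
$1$-form $b$ on $X$, put $b_{vw}=\int_{\gamma_{vw}}b$ and define forms on
$P$ by
\[
\hat f=\sum_vf(v)t_v,\qquad \hat b=\sum_{v,w}b_{vw}\,t_v\,dt_w .
\]
Then $\widehat{df}=d\hat f$. Geodesic triangles of bounded size bound
discs of bounded area and diameter. Therefore, on simplices near $x$,
\begin{equation}\label{eq:hat}
|\hat b|\le C\loc b(x),\qquad |d\hat b|\le C\loc{db}(x).
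\end{equation}
Moreover, we can write
\begin{equation}\label{eq:homotopy}
b=\phi^*\hat b+dk_b+e_b,\qquad |k_b|\le C\loc b,\quad |e_b|\le C\loc{db}.
\end{equation}
Indeed, let $k_v(x)$ be the integral of $b$ along the short geodesic from
$v$ to $x$, and put $k_b=\sum\varphi_vk_v$. Up to errors $O(\loc{db})$,
we have $dk_v=b$ and $k_w-k_v=-b_{vw}$. Now substitute these into
$dk_b=\sum\varphi_v\,dk_v+\sum\varphi_v(k_w-k_v)\,d\varphi_w$.

For a form $\beta$ on $P$, let
$\|\beta\|_1=\sum_\sigma\sup_\sigma|\beta|$.

\begin{lemma}\label{lem:h}
Suppose $X$ is quasi-isometric to a coarse $\PD(3)$ complex $Y$. Then
there are a $3$-cycle $y$ on $P$ with bounded coefficients, and a
function $h$ on $X$ with $dh$ bounded, with the following property. If
$\beta$ is a form on $P$ with $\|\beta\|_1+\|d\beta\|_1<\infty$, then
\begin{align*}
\int_X\phi^*\beta\wedge\omega_1&=\int_yd\hat h\wedge\beta+O(\|d\beta\|_1)
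&&\text{if }\deg\beta=2,\\
\int_X\phi^*\beta\wedge\omega_2&=O(\|d\beta\|_1)&&\text{if }\deg\beta=4.
\end{align*}
\end{lemma}

\begin{proof}
Using cut-offs, we may assume $\beta$ has compact support. Let $I$ denote
integration over simplices. Dupont's homotopy \cite{Du} between the
identity and $\W I$ is defined simplex by simplex, and is bounded in the
sup norm. Hence
\[
\int_X\phi^*\beta\wedge\omega_j=\langle z_j,I\beta\rangle+O(\|d\beta\|_1),
\]
where $z_j\colon c\mapsto\int_X\phi^*\W c\wedge\omega_j$ is a bounded
$2j$-cycle on $P_{6\epsilon_0}$.

Since $C^{-1}(Y)=0$, duality shows that $Fz_2$ is the boundary of a
bounded chain. The same then holds for $z_2$ in $P$, which proves the
second formula.

The cochain $\D'Fz_1$ is a bounded $1$-cocycle. It therefore equals
$\delta h_0$ for a Lipschitz function $h_0$ on the vertices of $Y$. Thus
$z_1=\partial(\pm F'\D h_0+e)$ with $e$ bounded. Transport $h_0$ to $V$
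by the quasi-isometry, and let $h=\sum h_0(v)\varphi_v$. Put
$y'=\pm F'\D(1)$, a bounded $3$-cycle. As $F'\D$ is controlled, the
coefficient of $\pm F'\D h_0$ on a simplex $\sigma$ is
$h(v)y'_\sigma+O(1)$, for any vertex $v$ of $\sigma$. Consequently
\[
\langle z_1,I\beta\rangle=\int_{y'}\hat h\,d\beta+O(\|d\beta\|_1)
=-\int_{y'}d\hat h\wedge\beta+O(\|d\beta\|_1).
\]
Take $y=-y'$.
\end{proof}

\subsection{}
Under the hypotheses of Lemma~\ref{lem:h}, define the alternating form
\[
\mu(a,b,c)=\int_y\hat a\wedge\hat b\wedge\hat c
\]
on triples of bounded $1$-forms, one of which is integrable.

\begin{prop}\label{prop:mu}
Let $a,b$ be bounded $1$-forms, one of which is $O_\infty(\rho)$ for an
integrable tame $\rho$. Put $E=\loc a\loc{db}+\loc{da}\loc b$. Then
\begin{align}
\Big|\int_Xa\wedge b\wedge\omega_1-\mu(dh,a,b)\Big|&\le C\int_XE,\label{eq:T1}\\
\Big|\int_Xa\wedge\tau\wedge b\wedge\omega_2\Big|&\le C\int_X\loc\tau E\label{eq:T2}
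\end{align}
for every bounded exact $2$-form $\tau$. If $b$ has compact support and
$f$, $dg$ are bounded, then
\begin{equation}\label{eq:T3}
|\mu(df,dg,b)|\le C\int_X\loc f\loc{dg}\loc{db}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:homotopy},
\[
a\wedge b-\phi^*(\hat a\wedge\hat b)=(dk_a+e_a)\wedge b+\phi^*\hat a\wedge(dk_b+e_b).
\]
By Stokes' formula and \eqref{eq:hat}, the integral of this form against
$\omega_1$ is $O(\int E)$. Also $\|d(\hat a\wedge\hat b)\|_1=O(\int E)$,
so Lemma~\ref{lem:h} gives \eqref{eq:T1}.

Write $\tau=dc$, where $c$ need not be bounded. Then
$\tau=\phi^*d\hat c+de_c$, and both $d\hat c$ and $e_c$ are
$O(\loc\tau)$. The difference between $a\wedge\tau\wedge b$ and
$\phi^*(\hat a\wedge d\hat c\wedge\hat b)$ is
\[
a\wedge de_c\wedge b+(dk_a+e_a)\wedge\phi^*d\hat c\wedge b
+\phi^*(\hat a\wedge d\hat c)\wedge(dk_b+e_b).
\]
Stokes' formula and the second part of Lemma~\ref{lem:h} give
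\eqref{eq:T2} in the same way. Finally, \eqref{eq:T3} follows from
Stokes' formula on $y$.
\end{proof}

\section{The coboundary inequality on a K\"ahler manifold}
\label{sect:kahler}

Consider the following inequality for real $1$-cochains $a\in\ell^p$ on a
complex of bounded geometry:
\begin{equation}\tag{$I_p$}
\inf_{f\in\ell^p}\|a-\delta f\|_p\le C\|\delta a\|_p .
\end{equation}

\begin{theorem}\label{thm:key}
Suppose $X$ is non-amenable and has no pluriharmonic sequence. Let $Y$ be
a uniformly acyclic complex of bounded geometry, quasi-isometric to $X$.
Then for each $p_0\in(1,2)$, the complex $Y$ satisfies $(I_p)$ for
$p_0\le p\le2$, with a constant independent of $p$.
\end{theorem}

We regard an almost closed $1$-form as a family of almost flat unitary
connections, one for each scale $\xi>0$. Averaging over scales against
$\xi^{-p-1}d\xi$ goes back to Schoenberg's embedding theorem; compare the
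passage from Hilbert spaces to $L^1$ in \cite{BGM}. The integration by
parts in Step~3 is that of Siu \cite{Siu}, used with cut-offs as in
\cite{Gr}.

\begin{proof}
By \eqref{eq:F} it is enough to prove $(I_p)$ on $P$. Suppose this fails.
Then there are exponents $p=p_i\in[p_0,2]$ and finitely supported
cochains $a=a_i$ with
\begin{equation}\label{eq:contra}
\|a\|_p=1,\qquad\inf_f\|a-\delta f\|_p\ge\tfrac12,\qquad\|\delta a\|_p\to0 .
\end{equation}
We drop the index $i$. All constants are independent of it, and $o(1)$
and $\limsup$ refer to $i\to\infty$.

\emph{Step 1: Scales.}
Let $\alpha=\phi^*\W a$, $A=\sum a^\sharp(v)\varphi_v$ and
$D=\sum(\delta a)^\sharp(v)\varphi_v$. Then
\[
\alpha=O_\infty(A),\quad d\alpha=O_\infty(D),\quad D\le CA,\quad
\|A\|_p\le C,\quad\|D\|_p\to0 .
\]
Put $B=\G A$, so that $\|B\|_p\le C$. The Green kernel is bounded below
near the diagonal, so $A\le CB$. On a small ball, $B$ is the sum of a
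non-negative harmonic function and the Dirichlet potential of $A$.
Harnack's inequality and interior estimates then show that $B$ is tame.

On $\Omega=X\times(0,\infty)$ consider the function $t(x,\xi)=\xi B(x)$
and the measure $d\nu=\xi^{-p-1}\,d\xi\,d\!\vol$. For $\Phi\ge0$,
\begin{equation}\label{eq:nu}
\int_\Omega\Phi(t)\,d\nu=\|B\|_p^p\int_0^\infty\Phi(t)\,t^{-p-1}\,dt .
\end{equation}
The sets $\Omega_N=\{|\log t|\le N\}$ have measure at most $C_N$, and
meet each $X\times\{\xi\}$ in a compact set. Call a sequence of functions
or forms on $\Omega$ \emph{negligible} if, on every $\Omega_N$, it is
uniformly bounded and tends to zero in $L^1(\nu)$. For instance, $\xi D$
is negligible, since $\xi D\le Ct$ and
$\int_{\Omega_N}\xi D\,d\nu\le C_N\int_XDB^{p-1}\to0$.

\emph{Step 2: Harmonic sections.}
Let $\nabla=d+\sqrt{-1}\,\xi\alpha$, a unitary connection on the trivial
line bundle over $X$. Its curvature is $O_\infty(\xi D)$. By Kato's
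inequality, $\nabla^*\nabla\ge\lambda_0>0$. Since $\alpha$ has compact
support, there is a unique $s=s_\xi$ with
\[
\nabla^*\nabla s=0,\qquad s-1\in L^2(X),
\]
and it depends continuously on $\xi$. Near infinity $s-1$ is harmonic, so
it tends to zero. As $\Delta|s|^2=2|\nabla s|^2$, we have $|s|\le1$. By
elliptic estimates, each derivative of $s$ along $X$ is uniformly bounded
on each $\Omega_N$. Put $U=1-|s|^2$. We claim that
\begin{gather}
|s-1|+|\nabla s|\le Ct\quad\text{where }t\le1,\label{eq:s1}\\
\int_{\Omega_{2N}}|\nabla s|^2\,d\nu\le CN\quad\text{for }N\ge1,\label{eq:s2}\\
\int_\Omega U^q\,d\nu\le C_q\quad\text{for every }q>1.\label{eq:s3}
\end{gather}

On $\{t<1\}$ we have $|\nabla^*\nabla1|\le C\xi A=-C\Delta t$. By Kato's
inequality, $|s-1|-Ct$ is subharmonic there. For large $C$ it is
non-positive on $\{t=1\}$, and it tends to zero at infinity. Hence
$|s-1|\le Ct$, and interior estimates give the rest of \eqref{eq:s1}.

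Since $p\le2$, it follows from \eqref{eq:nu} and \eqref{eq:s1} that the
region $e^{-2N}\le t\le1$ contributes $O(N)$ to \eqref{eq:s2}. Integrate
$2|\nabla s|^2=-\Delta U$ against a cut-off function of $t$ which is $1$
for $t\ge1$ and $0$ for $t\le1/2$. This shows that the region $t\ge1$
contributes $O(1)$.

For \eqref{eq:s3}, put $U'=\G(\min(1,t)^2)$. Then
$U'\ge c\min(1,t)^2$, because $t$ is tame. On $\{t<1\}$ we have
$-\Delta U\le Ct^2=-C\Delta U'$. The maximum principle gives $U\le CU'$
everywhere. Now use the boundedness of $\G$ on $L^q$, and
\eqref{eq:nu}, noting that $2q>p$.

\emph{Step 3: The sections are almost pluriharmonic.}
Split $\nabla=\nabla'+\nabla''$ by type, and put $\sigma=\nabla's$ and
$\beta=\nabla''\sigma$. The forms $\nabla^2\sigma$, $\nabla'\sigma$ and
$\beta+\nabla'\nabla''s$ are curvature terms, hence negligible. So is
$\Lambda\beta$, because $s$ is harmonic.

Fix a cut-off $0\le\zeta_0\le1$, equal to $1$ on $[-1,1]$ and supported
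in $[-2,2]$. For $N\ge1$, let $\zeta=\zeta_0(N^{-1}\log t)$. Since $B$ is
tame, $|d\zeta|+|dd^c\zeta|\le C/N$. Apply Stokes' formula to
$\zeta^2\sigma\wedge\overline{\nabla\sigma}\wedge\omega_2$, use
\eqref{eq:hr}, and integrate over $\xi$. We get
\[
\int\zeta^2|\beta|^2\,d\nu\le C\int\zeta\,|d\zeta|\,|\nabla s|\,|\beta|\,d\nu+o(1).
\]
By \eqref{eq:s2} and the Cauchy--Schwarz inequality,
$\limsup\int\zeta^2|\beta|^2d\nu\le C/N$. As $N$ is arbitrary, $\beta$ is
negligible.

Up to negligible terms, $dd^c|s|^2$ is therefore the semipositive form
\[
2\sqrt{-1}\,\big(\nabla's\wedge\overline{\nabla's}
+\overline{\nabla''s}\wedge\nabla''s\big).
\]
The norm of a semipositive form is at most its trace. This gives the
first of the two estimates
\begin{equation}\label{eq:U}
|dd^cU|\le-\Delta U+\text{negligible},\qquad|dU|\le C_1U+\text{negligible},
\end{equation}
in which $C_1$ depends only on $X$.

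For the second, let $(x,\xi)\in\Omega_N$, and use the radial gauge on
$B(x,\epsilon_0)$. In this gauge the connection form is
$O_\infty(\xi D)$. Let $s_0$ be the harmonic function with the same
boundary values as $s$. Then $|s_0|\le1$, and $s-s_0$ is $O(C_N\xi D)$ in
$C^1$ near $x$. After a rotation we may assume $s_0(x)\ge0$. The gradient
estimate for the non-negative harmonic function $1-\re s_0$ gives
$\big|d|s_0|^2\big|\le C_1(1-|s_0|^2)$ at $x$, as required.

\emph{Step 4: The sections are almost parallel.}
Let $1<q\le2$ and $\eta>0$, and put $U_\eta=U+\eta$. By \eqref{eq:U},
\begin{align*}
|dd^cU_\eta^q|&\le q(q-1)U_\eta^{q-2}|dU|^2-qU_\eta^{q-1}\Delta U+\text{negligible}\\
&\le-\Delta U_\eta^q+4C_1^2(q-1)U_\eta^q+\text{negligible}.
\end{align*}
Apply \eqref{eq:np} to $\rho=\zeta U_\eta^q$ for each $\xi$. Move
$\Delta$ onto $\zeta$ by parts, and bound the cross terms by
\eqref{eq:U}. Integrating over $\xi$, we find
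\[
\int\zeta U_\eta^q\,d\nu\le4C_0C_1^2(q-1)\int\zeta U_\eta^q\,d\nu
+\frac CN\int_{\Omega_{2N}}U_\eta^q\,d\nu+o(1).
\]
Fix $q$ with $4C_0C_1^2(q-1)\le1/2$. Let $i\to\infty$, and then
$\eta\to0$. By \eqref{eq:s3} we obtain
$\limsup\int\zeta U^q\,d\nu\le CC_q/N$. Hence $U$ is negligible.

Since $2\int\zeta|\nabla s|^2d\nu=-\int U\Delta\zeta\,d\nu$, the form
$\nabla s$ is negligible too. By \eqref{eq:interp}, so is
$\loc{\nabla s}$.

\emph{Step 5: An approximate primitive.}
Take a smooth $\chi_0\ge0$ supported in $[-2,-1]$ with integral $1$. For
large $N$ let $\chi_N(u)=N^{-1}\chi_0(u/N)$, and define
\[
f(x)=-\int_0^\infty\chi_N(\log t)\,\im s_\xi(x)\,\frac{d\xi}{\xi^2}.
\]
By \eqref{eq:s1}, $|f|\le CB$. Since
$\im ds=\im\nabla s-\xi\alpha\re s$, we have
\[
df=\alpha\int\chi_N\re s\,\frac{d\xi}\xi
-d\log B\int\chi_N'\im s\,\frac{d\xi}{\xi^2}
-\int\chi_N\im\nabla s\,\frac{d\xi}{\xi^2}.
\]
By \eqref{eq:s1}, the first term is $\alpha+O(e^{-N}B)$ and the second is
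$O(B/N)$. Jensen's inequality bounds the contribution of the third, and
we get
\[
\big\|\loc{df-\alpha}\big\|_p\le\frac CN
+C_N\Big(\int_{\Omega_{3N}}\loc{\nabla s}^p\,d\nu\Big)^{1/p}=\frac CN+o(1).
\]

Let $vw$ be an edge of $P$, and let $o\in V$ be closest to the midpoint
of $\gamma_{vw}$. Every vertex $u$ such that $\varphi_u$ is not
identically zero on $\gamma_{vw}$ is adjacent or equal to $o$. On the
edges between these vertices, $a$ differs by $O(D(v))$ from the
coboundary of $u\mapsto a(o,u)$. Hence
$\int_{\gamma_{vw}}\alpha=a(v,w)+O(D(v))$. It follows that
$\|a-\delta(f|_V)\|_p\le C/N+o(1)$, with $f|_V\in\ell^p$. For large $N$
this contradicts \eqref{eq:contra}.
\end{proof}

\section{The coboundary inequality on a $\PD(3)$ complex}
\label{sect:lp}

\begin{prop}\label{prop:lp}
Let $Y$ be a non-amenable coarse $\PD(3)$ complex. Then $(I_p)$ cannot
hold for all $p\in(1,2]$ with locally bounded constants.
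\end{prop}

The passage from coboundary inequalities to hyperbolicity by duality
appears, for groups and compact manifolds, in \cite{KiK,KN,BS,Ru}. Step~2
below is a case of the stability of exactness along the $\ell^p$ scale,
which goes back to Shneiberg \cite{Sh}. Step~3 is a standard construction
of $\ell^q$-classes; compare \cite{BP}.

We use two known facts. First, a simply connected $2$-complex with
attaching maps of bounded length has hyperbolic $1$-skeleton, provided
each edge loop of length $L$ bounds a $2$-chain of $\ell^1$-norm at most
$CL$ \cite[Theorem 2.30]{GM}. Second, given a hyperbolic graph there is
an $\epsilon>0$ with the following property. For any base vertex $o$,
assign length $e^{-\epsilon d(o,e)}$ to each edge $e$. Then geodesics of
the original graph minimize the new length up to a factor independent of
$o$ \cite[Theorem 5.1]{BHK}.

\begin{proof}
Suppose $(I_p)$ holds as stated. By non-amenability,
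$\|f\|_q\le Cq\|\delta f\|_q$ for $f\in\ell^q$.

\emph{Step 1: $Y$ is hyperbolic.}
Let $z$ be an embedded edge loop of length $L$. It bounds a finite
integral chain, so $\D'z=\delta a$ for a finitely supported integral
cochain $a$. Choose such an $a$ with $\|a\|_2$ minimal. By $(I_2)$, we
have $a=\delta f+e$ with $\|e\|_2\le C\sqrt L$ and
$\|f\|_2\le C(\|a\|_2+\sqrt L)$.

For $u\in[1/3,2/3]$, the function $\lfloor f+u\rfloor$ has finite
support. Put $a_u=a-\delta\lfloor f+u\rfloor$. On an edge starting at
$v$,
\[
a_u=\lfloor f(v)+u\rfloor-\lfloor f(v)+u-e\rfloor .
\]
If $|f(v)|<1/6$, then $|a_u|\le C|e|$ on this edge. On any edge, the
average of $a_u^2$ over $u$ is at most $C(e^2+|e|)$. At most
$C\|f\|_2^2$ edges have $|f(v)|\ge1/6$. Minimality therefore gives
\[
\|a\|_2^2\le C\big(\|e\|_2^2+\|e\|_2\|f\|_2\big)\le C\big(L+\sqrt L\,\|a\|_2\big).
\]
Thus $\|a\|_1\le\|a\|_2^2\le CL$. Applying $\D$ and the homotopy, we see
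that $z$ bounds a chain of $\ell^1$-norm at most $CL$. Every loop is a
sum of embedded loops, so $Y$ is hyperbolic.

\emph{Step 2: For each $q\ge2$, every $1$-cocycle in $\ell^q$ lies in
$\delta\ell^q$.}
For $q=2$ this follows from $(I_2)$, as $\delta\ell^2$ is closed. Let $q$
range over a compact subinterval of $[2,\infty)$, and let $p$ be the
conjugate exponent. By $(I_p)$ and the Hahn--Banach theorem, each
$1$-cycle $z\in\ell^q$ bounds a $2$-chain of norm at most $C\|z\|_q$. By
duality, each $2$-cocycle $c\in\ell^q$ is the coboundary of a $1$-cochain
of norm at most $C\|c\|_q$. So if our claim holds for $q$, then $(I_q)$
holds, with a constant depending only on the interval. It now suffices to
deduce the claim for $q_1=(1+\kappa)q$, for all $\kappa>0$ below a bound
that depends only on the interval.

Let $a$ be a cocycle with $\|a\|_{q_1}=1$, and put $A=a^\sharp$. We
multiply cochains by functions using the initial vertices of edges. Then
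$\|A^\kappa a\|_q\le C$ and $\|\delta(A^\kappa a)\|_q\le C\kappa$. By
$(I_q)$,
\[
A^\kappa a=\delta f+e,\qquad\|f\|_q\le C,\quad\|e\|_q\le C\kappa .
\]
Put $B=\max\big(A,(f^\sharp)^{q/q_1}\big)$ and $g=B^{-\kappa}f$. Then
$\|B\|_{q_1}\le C$, $|g|\le B$ and $|e|\le CB^{1+\kappa}$. Since $\log B$
is uniformly Lipschitz,
\[
a-\delta g=\big(1-(A/B)^\kappa\big)a+B^{-\kappa}e+O(\kappa B).
\]
The first term is $O(\kappa B)$, because $x(1-x^\kappa)\le\kappa$ on
$[0,1]$. For the second, the bound on $|e|$ gives
$|B^{-\kappa}e|^{q_1}\le C|e|^q$. Hence
$\|a-\delta g\|_{q_1}\le C\sqrt\kappa\le1/2$ for small $\kappa$, while
$\|g\|_{q_1}\le C$. Iterating and summing a geometric series, we get
$a\in\delta\ell^{q_1}$.

\emph{Step 3: A contradiction.}
Take a geodesic segment of length $2L$, with midpoint $o$ and an endpoint
$x_+$. Let $u$ be the distance to $x_+$ for the edge lengths
$e^{-\epsilon d(o,e)}$. Balls grow at most exponentially, so for a fixed
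large $q$ we have $\|\delta u\|_q\le C$, independently of $L$. By Step~2,
$\|u-u_0\|_q\le C$ for some constant $u_0$. But $u\le Ce^{-\epsilon L/2}$
on the last quarter of the segment, while $u\ge c>0$ on its first half.
This is impossible for large $L$.
\end{proof}

\section{Hodge theory along a pluriharmonic sequence}
\label{sect:hodge}

\begin{prop}\label{prop:hodge}
Suppose $X$ is uniformly simply connected and quasi-isometric to a coarse
$\PD(3)$ complex. Then $X$ is non-amenable and has no pluriharmonic
sequence.
\end{prop}

The proof occupies this section. Let $h$ and $\mu$ be as in
\S\ref{sect:duality}.

\subsection{}
Regard a pluriharmonic sequence as a single function $\rho$ on
$X\times\N$, and let $\B$ be the space of real functions on $X\times\N$
which are $O_\infty(1)$. Put $\psi=\log\rho$, $\theta=d\psi$ and
$\theta^c=J\theta$. Let $\lim$ be the limit along a non-principal
ultrafilter on $\N$. For a function $f$, a form $\beta$ and a $4$-form
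$\Phi$, all of finite sup norm, set
\[
m(f)=\lim\int_X\rho f,\qquad\|\beta\|^2=m(|\beta|^2),\qquad
\langle\Phi\rangle=\lim\int_X\rho\,\Phi\wedge\omega_2 .
\]
Let $L^2(m)$ be the Hausdorff completion of $\B$ for $\|\cdot\|$.

Tameness, \eqref{eq:smooth} and \eqref{eq:interp} give
\begin{equation}\label{eq:mean}
\|\loc{S\beta}\|+\|Q\beta\|\le C\|\beta\|,\qquad\lim\int_X\loc{dd^c\rho}=0 .
\end{equation}
In particular, $\|d\theta^c+\theta\wedge\theta^c\|=0$. Integrating by
parts twice, we find $m(\Delta f)=0$ for $f\in\B$. Applied to $f^2$, this
gives $\|df\|^2=-m(f\Delta f)$. If only $df$ is assumed bounded, then
$(dd^cf)^2=-dd^c(df\wedge d^cf)$ yields in the same way
\begin{equation}\label{eq:bochner}
\langle(dd^cf)^2\rangle=0,\qquad\text{hence}\qquad\|dd^cf\|=\|\Delta f\| .
\end{equation}

Let $\I\subset L^2(m)$ be the subspace of limits of sequences $c_j\in\B$
with $\|dc_j\|\to0$.

\begin{lemma}\label{lem:ergodic}
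The orthogonal complement of $\Delta\B$ in $L^2(m)$ is contained in $\I$.
\end{lemma}

\begin{proof}
The operator $T=(1-\Delta)^{-1}$ preserves $\B$, positivity, the
constants and $m$. Thus $(Tf)^2\le T(f^2)$, and $T$ extends to a
contraction of $L^2(m)$. Suppose $f\perp\Delta\B$. Since
$T-1=\Delta T$, we have $T^*f=f$, and so $Tf=f$. Choose $f_j\in\B$
tending to $f$, and put $c_j=Tf_j$. Then $c_j\to f$ and
$\Delta c_j=c_j-f_j\to0$. Hence $\|dc_j\|\to0$.
\end{proof}

\subsection{}
Assume first that $X$ is amenable, and use the sequence from
Lemma~\ref{lem:weights}(1). Then $\|\loc\theta\|=0$. We show that $dh$
is both non-trivial and trivial on average.

We first claim that there is a $c_0>0$ such that
\begin{equation}\label{eq:nontrivial}
\|\loc{dH}\|\ge c_0\qquad\text{for all }H\in h+\B .
\end{equation}
Let $g=\sqrt{\rho_k}$, let $f\in C_c^\infty(X)$, and put $b=d^cSf$. Then
$\int dg\wedge b\wedge\omega_1=-\int Sg\,\Delta f$. Also
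$\|\loc{db}\|_2\le C\|\Delta f\|_2$, by \eqref{eq:ddc} and
\eqref{eq:smooth}. Since $\mu$ is alternating,
\[
\mu(dh,dg,b)=-\mu(dg,dH,b)-\mu(d(H-h),dg,b).
\]
From \eqref{eq:T1} and \eqref{eq:T3} we get
\[
\Big|\int Sg\,\Delta f\Big|\le
\big(C\|g\loc{dH}\|_2+C_H\|\loc{dg}\|_2\big)\|\Delta f\|_2 ,
\]
with $C$ independent of $H$. As $X$ is complete and of infinite volume,
the functions $\Delta f$ are dense in $L^2(X)$. So the bracket is at
least $\|Sg\|_2$. When $k\to\infty$ we have $\|\loc{dg}\|_2\to0$ and
$\|Sg-g\|_2=\|Q\,dg\|_2\to0$. This proves \eqref{eq:nontrivial}.

Now let $\lambda>0$, $u=(\lambda-\Delta)^{-1}\Delta h\in\B$ and $H=h+u$.
Then $\Delta H=\lambda u$. Since $\|\theta\|=0$, integration by parts
gives
\begin{equation}\label{eq:resolvent}
\|dH\|^2+\lambda\|u\|^2=m(\langle dh,dH\rangle)
=\lim\int\rho\,dh\wedge b\wedge\omega_1,\qquad b=d^cH .
\end{equation}
The first equality shows that $\lambda\|u\|^2\le C$. By
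\eqref{eq:bochner}, $\|db\|=\lambda\|u\|\le C\sqrt\lambda$.

Substitute $b=dQb+Q\,db+Sb$ in the last integral of
\eqref{eq:resolvent}. The first summand contributes zero, by Stokes'
formula. The second contributes $O(\|db\|)$, by \eqref{eq:mean}. For the
third, apply \eqref{eq:T1} to $dh$ and $\rho Sb$. As
$\mu(dh,dh,\rho Sb)=0$, this contribution is also $O(\|db\|)$. Therefore
$\|dH\|^2\le C\sqrt\lambda$. The function $SH$ lies in $h+\B$ and
satisfies $\|\loc{dSH}\|\le C\lambda^{1/4}$. For small $\lambda$ this
contradicts \eqref{eq:nontrivial}.

\subsection{}
Thus $X$ is non-amenable. Suppose it has a pluriharmonic sequence.
Applying the definition of $\lambda_0$ to $c\sqrt\rho$, we get
\begin{equation}\label{eq:gap}
\sqrt{\lambda_0}\,\|c\|\le\|dc\|+\tfrac12\|c\,\theta\|\qquad(c\in\B).
\end{equation}
In particular $\|\theta\|>0$. We shall prove that
$\|\theta\|^2\le C\epsilon$ for every $\epsilon>0$, which is absurd.
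Below, $C$ is independent of $\epsilon$ and of the choices made.

\emph{Step 1: There are $H=h+u\in h+\B$ and $c\in\B$ such that
$\beta=d^cH+c\,\theta^c$ satisfies $\|d\beta\|<\epsilon$.}

The subspace $\Delta\B+|\theta|^2\I$ is dense in $L^2(m)$. Indeed, if $f$
is orthogonal to it, then $f\in\I$ by Lemma~\ref{lem:ergodic}. Hence
$\|f\theta\|=0$, and $f=0$ by \eqref{eq:gap}. So we may choose
$H\in h+\B$ and $c_\infty\in\I$ with
$\|\Delta H-c_\infty|\theta|^2\|<\epsilon$.

Let $c_j\to c_\infty$ with $\|dc_j\|\to0$, and consider the $(1,1)$-forms
$\gamma_j=dd^cH-c_j\,\theta\wedge\theta^c$. By \eqref{eq:bochner} and
Stokes' formula,
\[
\langle\gamma_j^2\rangle
=-2\lim\int c_j\,\theta\wedge d^c\rho\wedge dd^cH\wedge\omega_2
=\pm2\langle dc_j\wedge\theta\wedge\theta^c\wedge d^cH\rangle ,
\]
which tends to zero as $j\to\infty$. By \eqref{eq:hr},
$\|\gamma_j\|\to\|\Delta H-c_\infty|\theta|^2\|$. Finally,
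$\|d(d^cH+c_j\theta^c)-\gamma_j\|\le C\|dc_j\|$. Take $c=c_j$ with $j$
large.

\emph{Step 2: There is $g\in\B$ such that $\tau=\theta\wedge dH-dd^cg$
satisfies $\|\Lambda\tau\|<\epsilon$.}

For $f\in\B$, Stokes' formula gives
\[
m\big(f\,\Lambda(\theta\wedge dH)\big)=-\lim\int\rho\,df\wedge dH\wedge\omega_1 .
\]
Thus $\Lambda(\theta\wedge dH)$ is orthogonal to $\I$. By
Lemma~\ref{lem:ergodic}, it lies in the closure of $\Delta\B$.

\emph{Step 3: $\|\tau\|\le C\epsilon$.}

The form $\rho\,\theta\wedge dH\wedge dd^cg$ equals
$d(\rho\,dH\wedge dd^cg)$. Together with \eqref{eq:bochner}, this gives
$\langle\tau\wedge dd^cg\rangle=0$. Now
$J\tau=\theta^c\wedge d^cH-dd^cg=\theta^c\wedge\beta-dd^cg$. Put
$a=d^c\rho=\rho\,\theta^c$. By \eqref{eq:hr},
\begin{equation}\label{eq:tau}
\|\tau\|^2-\|\Lambda\tau\|^2=-\lim\int a\wedge\tau\wedge\beta\wedge\omega_2 .
\end{equation}
The form $\tau=d(\psi\,dH-d^cg)$ is exact, so
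\[
\tau\wedge\beta=dQ\tau\wedge\beta+S\tau\wedge dQ\beta
+S\tau\wedge Q\,d\beta+S\tau\wedge S\beta .
\]
Recall that $\loc a\le C\rho$ and $\lim\int\loc{da}=0$. By Stokes'
formula and \eqref{eq:mean}, the first summand contributes
$O(\|\tau\|\|d\beta\|)$ to \eqref{eq:tau}, and the second contributes
zero. The third contributes $O(\|\tau\|\|d\beta\|)$ by \eqref{eq:mean}.
So does the fourth, by \eqref{eq:T2} and \eqref{eq:mean}, since $S\tau$
is exact. Hence $\|\tau\|^2\le\epsilon^2+C\epsilon\|\tau\|$.

\emph{Step 4: $\|\theta\|^2\le C\|\tau\|$.}

By \eqref{eq:T1},
\[
\|\theta\|^2=\lim\int\theta\wedge a\wedge\omega_1=\lim\mu(dh,\theta,a)
=-\lim\int_yd\hat\psi\wedge d\hat h\wedge\hat a .
\]
The $1$-form $b=\psi\,dh-u\,\theta-d^cg-Q\tau$ satisfies $db=S\tau$, and
$b-\psi\,dh$ is bounded. The form $\widehat{\psi\,dh}-\hat\psi\,d\hat h$
also has finite sup norm: it does not change when a constant is
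subtracted from $\psi$, and $\psi$ is Lipschitz. So
$\hat b-\hat\psi\,d\hat h$ has finite sup norm, uniformly in $k$. Since
$\lim\|d\hat a\|_1=0$, Stokes' formula on $y$ allows us to replace
$d\hat\psi\wedge d\hat h$ by $d\hat b$. By \eqref{eq:hat} and
\eqref{eq:mean},
\[
\|\theta\|^2=-\lim\int_yd\hat b\wedge\hat a\le C\,m(\loc{S\tau})\le C\|\tau\| .
\]
Steps 3 and 4 give $\|\theta\|^2\le C\epsilon$. This completes the proof
of Proposition~\ref{prop:hodge}.\qed

\section{K\"ahler manifolds quasi-isometric to $3$-manifolds}
\label{sect:proof}

\begin{proof}[Proof of Theorem \ref{thm:pd}]
Suppose $X$ is quasi-isometric to a coarse $\PD(3)$ complex $Y$. Then $X$
is noncompact. By Proposition~\ref{prop:hodge}, it is non-amenable and
has no pluriharmonic sequence. By Theorem~\ref{thm:key}, $Y$ satisfies
$(I_p)$ for all $p\in(1,2]$, with locally bounded constants. This
contradicts Proposition~\ref{prop:lp}.
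\end{proof}

To pass to $3$-manifolds, we need a uniform version of the one-end
theorem of \cite{Gr,ABR,NR}.

\begin{lemma}\label{lem:ends}
Let $X$ be uniformly simply connected. For each $r$ there is an $L$ such
that, for every $x\in X$, at most one component of
$X\setminus\overline B(x,r)$ is not contained in $B(x,L)$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $r$. Uniform simple connectivity
gives a radius $r'$ such that every $1$-form $b$ can be written on
$B(x,r+2)$ as $dk+O(\sup_{B(x,r')}|db|)$. Indeed, in the notation of
\S\ref{sect:duality}, take $k=\sum\varphi_v(b_{ov}+k_v)$, with $o\in V$
near $x$.

Suppose two components $U_0,U_1$ leave $B(x,L)$, with $L$ large. Each has
volume at least $cL$ outside $B(x,r'+r+2)$. Choose smooth, compactly
supported probability densities $\sigma_0,\sigma_1$ in these two regions,
with $\|\sigma_j\|_2\le CL^{-1/2}$. Apply the Riesz representation
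theorem in the Hilbert space of finite-energy functions modulo constants.
It gives a smooth $f$ with $df\in L^2$ such that
\[
\int\langle df,dw\rangle=\int w(\sigma_1-\sigma_0)\qquad\text{whenever }dw\in L^2 .
\]
Thus $\Delta f=\sigma_0-\sigma_1$, and $\|dd^cf\|_2\le CL^{-1/2}$ by
\eqref{eq:ddc}. The form $dd^cf$ is harmonic on $B(x,r'+1)$, so it is
pointwise $O(L^{-1/2})$ on $B(x,r')$.

Choose a smooth $w$ with $|dw|\le C$, equal to $0$ off $U_1$ and to $1$
on $U_1\setminus B(x,r+1)$. Write $d^cf=dk+O(L^{-1/2})$ on $B(x,r+2)$.
The form $dw$ is closed and compactly supported in this ball, so
\[
1=\int dw\wedge d^cf\wedge\omega_1=O(L^{-1/2}).
\]
This bounds $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $X$ and $M$ are quasi-isometric and noncompact.

\emph{Step 1.} The conclusion of Lemma~\ref{lem:ends} is invariant under
quasi-isometry, so it holds for $M$. Given $B(x,r)\subset M$, enclose it
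in a compact smooth domain inside $B(x,r+1)$, and add to this domain its
bounded complementary components. We get a compact domain $N$ with
connected complement, contained in $B(x,L)$ for some $L=L(r)$.

\emph{Step 2.} Since $M$ is simply connected, it is orientable and
$H^1(M)=0$. By duality and excision,
\[
H_2(N)\cong H^1(N,\partial N)\cong H^1(M,M\setminus\operatorname{int}N)=0 .
\]
Also $H_j(N)=0$ for $j\ge3$. As $M$ is uniformly simply connected, it is
therefore uniformly acyclic.

\emph{Step 3.} A manifold of bounded geometry is bi-Lipschitz to a
simplicial complex of bounded geometry which triangulates it
\cite[Theorem 2.1]{At}. By Step~2, such a triangulation of $M$ is a
coarse $\PD(3)$ complex. This contradicts Theorem~\ref{thm:pd}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
If $G$ is the fundamental group of a closed $3$-manifold, apply
Theorem~\ref{thm:main} to its universal cover. If $G$ is a $\PD(3)$
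group, pass to an orientable subgroup of index at most $2$, and apply
Theorem~\ref{thm:pd} to the complex described in \S\ref{sect:duality}.
The last assertion follows by taking for $X$ the universal cover of a
compact K\"ahler manifold.
\end{proof}

\begin{remark}\label{rem:tate}
Theorem~\ref{thm:main} fails if $X$ is only assumed to be simply
connected. Take a projective family of elliptic curves
$\pi\colon E\to\{|z|<2\}$ with smooth total space, whose only singular
fiber is an irreducible nodal curve over $0$. Let $\omega_E$ be a
K\"ahler form on $E$, and let $\omega_{\mathbb D}$ be the Poincar\'e form
of the unit disc $\mathbb D$. Give $Z=\pi^{-1}(\mathbb D)$ the K\"ahler
form $\omega_E+\pi^*\omega_{\mathbb D}$.

Near infinity, this metric is asymptotic with all derivatives to products
of the hyperbolic plane with smooth fibers from a compact family. So it
has bounded geometry. The surface $Z$ retracts onto the nodal fiber,
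whence $\pi_1(Z)=\Z$. A generator of $H^1(Z;\Z)$ is represented by a
smooth map $E\to\R/\Z$. Lift it to a function $u$ on the universal cover
$X$ of $Z$. The function $u$ is Lipschitz, and it is a quasi-isometry on
each fiber of $X\to\mathbb D$, uniformly. Paths in $\mathbb D$ lift to
paths in $X$ of comparable length, up to an additive constant. Hence
$(\pi,u)\colon X\to\mathbb H^2\times\R$ is a quasi-isometry.
\end{remark}

\end{document}
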